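# Zamolodchikov integrability: a proof of the Galashin–Pylyavskyy conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galashin and Pylyavskyy conjectured that every bipartite T-system of affine ⊠ finite type satisfies linear recurrences, and that every one of affine ⊠ affine type grows like $e^{cn^2}$. We prove both statements, without using a classification, for all skew-symmetrizable exchange matrices. In the first case the characteristic roots are indexed by weights of a finite Weyl group, and the coefficients are conserved elements of the upper cluster algebra. In the second case we construct a proper convex conserved quantity. We also compute the algebraic entropy of every bipartite T-system.

## 1. Introduction

Let $V=V_0\sqcup V_1$ be a finite set with both parts nonempty, and read the index of $V_n$ modulo 2. Let $A,B$ be nonnegative integer $V\times V$ matrices such that:

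- $A_{vu}=B_{vu}=0$ when $u,v$ lie in the same part, and $A_{vu}B_{vu}=0$ for all $u,v$;
- $DA$ and $DB$ are symmetric for some positive integer diagonal matrix $D$;
- $AB=BA$, and $A+B$ is irreducible.

These data are equivalent to a connected bipartite recurrent exchange matrix [GP1, Ch]. Quivers are the case $D=1$. The basic example is the tensor product of two bipartite diagrams, with $A=A'\otimes1$ and $B=1\otimes B'$.

The *T-system* is the family $T_v(n)\in K=\mathbb Q(x_u:u\in V)$, for $n\in\mathbb Z$ and $v\in V_n$, defined by $T_v(n)=x_v$ for $n=0,1$ and
$$T_v(n+1)\,T_v(n-1)=\prod_u T_u(n)^{A_{vu}}+\prod_u T_u(n)^{B_{vu}}\qquad(v\in V_{n+1}).\tag{1}$$
We abbreviate the right side to $T(n)^A+T(n)^B$. Let $S$ be the shift $n\mapsto n+1$ on sequences, and let $\varphi$ be the automorphism of $K$ with $\varphi T_v(n)=T_v(n+2)$. For a Laurent polynomial $f$, let $\|f\|$ be the largest absolute value of an exponent in $f$.

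Let $\mu_A,\mu_B$ be the spectral radii. By symmetry we assume $\mu_A\ge\mu_B$. There are four classes:

| class | condition |
|---|---|
| finite ⊠ finite | $\mu_A<2$ |
| affine ⊠ finite | $\mu_B<\mu_A=2$ |
| affine ⊠ affine | $\mu_B=\mu_A=2$ |
| wild | $\mu_A>2$ |

### Previous results

Di Francesco and Kedem [DK1, DK2] solved the Q- and T-systems of type $A_r$. They used linear recurrences with conserved coefficients, and deduced Laurent positivity. Positivity is now known for all skew-symmetrizable cluster algebras [LS, GHKK]. Which T-systems have such recurrences remained open.

The finite ⊠ finite systems are exactly the periodic ones. Periodicity for tensor products is Keller's theorem [Ke]. The classification is due to Galashin and Pylyavskyy for quivers [GP1] and to Chin in general [Ch].

Galashin and Pylyavskyy also classified the affine ⊠ finite quivers [GP2] and the affine ⊠ affine quivers [GP3]. They proved that linear recurrences can occur only in the first two classes, and that wild quivers have nonzero entropy. They conjectured that affine ⊠ finite systems satisfy linear recurrences and grow exponentially, and that affine ⊠ affine systems grow like $e^{cn^2}$ and have zero entropy. See [GP3, Conjecture 1.7] and the survey [GI, §6].

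The conjecture was known in the following cases:

- $B=0$, by Assem–Reutenauer–Smith [ARS] and Keller–Scherotzke [KS] (see also [Pa]);
- all components of $A$ and $B$ are paths or cycles [Py, GP2, GP3];
- twists of affine diagrams [GP3].

For Q-systems, Williams [Wi] constructed Lie-theoretic conserved quantities. As far as I know, the general conjecture was open, for example for $\hat E_8\otimes E_8$ and $\hat E_8\otimes\hat E_8$.

### New results

**Theorem 1.** Fix $v$, and let $n\to+\infty$ with $v\in V_n$.

1. In the affine ⊠ finite case, $T_v$ satisfies a linear recurrence and $\|T_v(n)\|\asymp n$. For all positive real initial values, $n^{-1}\log T_v(n)$ has a finite positive limit.
2. In the affine ⊠ affine case, $\|T_v(n)\|\asymp n^2$. For all positive real initial values, $n^{-2}\log T_v(n)$ has a finite positive limit.
3. In the wild case, $n^{-1}\log\|T_v(n)\|\to\log\rho$, where $\rho>1$ and $\rho+\rho^{-1}=\mu_A$.

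Parts 1 and 2 prove the conjecture. Each has a sharper form.

Suppose $\mu_B<\mu_A=2$. The components $\Gamma_1,\dots,\Gamma_r$ of $A$ are affine Dynkin diagrams (see §2). Let $\delta^j$ be the primitive positive integer vector on $\Gamma_j$ with $A\delta^j=2\delta^j$. For $v\in\Gamma_j$ write $\delta_v=\delta^j_v$. Every $\Gamma_j$ has a vertex with $\delta_v=1$ [Kac, Ch. 4].

Since $B$ preserves $\ker(2-A)$, there is a matrix $C$ with
$$(2-B)\delta^j=\sum_iC_{ij}\,\delta^i ,$$
and $2-C$ is a nonnegative integer matrix. The operator $2-B$ is self-adjoint and positive definite for the form defined by $D$, and the $\delta^j$ are orthogonal. Hence $C_{ii}\in\{1,2\}$, and $(2C_{ij}/C_{ii})$ is a Cartan matrix of finite type.

Let $P=\bigoplus\mathbb Z\omega_j$ be its weight lattice and $W$ its Weyl group. With $\alpha_i=\sum_jC_{ij}\omega_j$, the simple reflections are
$$s_i\omega_i=\omega_i-\tfrac{2}{C_{ii}}\alpha_i,\qquad s_i\omega_j=\omega_j\quad(j\ne i).$$
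Put $Q_+=\sum_i\mathbb Z_{\ge0}\alpha_i$. For $v\in\Gamma_j$ define the finite set
$$\Omega_v=\{\omega\in P: W\omega\subset\delta_v\omega_j-Q_+\}.$$
When all $C_{ii}=2$, this is the set of weights of the irreducible representation with highest weight $\delta_v\omega_j$.

By Kronecker's theorem on algebraic integers, there is an even $m>0$ such that every eigenvalue of $A$ has the form $2\cos(2\pi k/m)$. Fix such an $m$.

**Theorem 2.** In the affine ⊠ finite case there are $\lambda_1,\dots,\lambda_r$, algebraic over $K$, with the following properties. Write $\lambda^\omega=\prod\lambda_j^{k_j}$ for $\omega=\sum k_j\omega_j$.

1. The sums $I_j=\sum_{\omega\in W\omega_j}\lambda^\omega$ are algebraically independent elements of $K$. They are fixed by $\varphi$ and are integer Laurent polynomials in every cluster.
2. For every $v$ and all times,
$$\prod_{\omega\in\Omega_v}\bigl(S^m-\lambda^\omega\bigr)\,T_v=0 .$$
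The coefficients of this recurrence lie in $\mathbb Z[I_1,\dots,I_r]$.

For $\hat A_1\otimes A_r$ and $j=1$ the order in $S^m$ is $r+1$, as in [DK1]. For $\hat E_8\otimes E_8$, the extending vertex over the adjoint node satisfies a recurrence of order 241 in $S^{60}$.

**Theorem 3.** In the affine ⊠ affine case, let $\nu$ be a positive eigenvector of $A+B$.

1. There is a convex function $H>0$ on $\operatorname{im}(A-B)$, with compact sublevel sets, such that for all positive real initial values
$$\lim_{n\to\infty}n^{-2}\log T_v(n)=\nu_v\,H\bigl((A-B)\log x\bigr).$$
It is conserved by the dynamics.
2. Along every positive real solution, the ratio of the two monomials in (1) is bounded away from $0$ and $\infty$.
3. For all $u,v$, the largest exponent of $x_u$ in $T_v(n)$ is a quasi-polynomial in $n$ of degree exactly 2. So is the smallest exponent.

The argument reverses the logic of [DK2]: we deduce linear recurrences from positivity. Positivity makes degrees convex functions of the initial data, which gives degree bounds (§3). A non-archimedean expansion and the Borel–Dwork method then give recurrences (§4). The Weyl group arises from Galois conjugation (§5). Theorem 3 combines convexity with preservation of volume (§6).

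The further conjecture of [GP3], that affine ⊠ affine Y-systems are Arnold–Liouville integrable, is not proved here.

## 2. Preliminaries

### The linear equation

The matrices $A$ and $B$ are self-adjoint for $\langle f,f'\rangle=f^{\mathsf T}Df'$. They commute with $A+B$, so its Perron eigenvector $\nu>0$ satisfies $A\nu=\mu_A\nu$ and $B\nu=\mu_B\nu$. In particular, if $\mu_A=2$ then every component of $A$ is affine.

For $w\in\mathbb R^V$, let $w^{[n]}$ be its restriction to $V_n$, extended by zero. Self-adjointness gives $|\nu^{[0]}|=|\nu^{[1]}|$, and we scale $\nu$ so that both equal 1. Inequalities between vectors are entrywise. In a recurrence centred at time $n$, functions such as $\log$ and $\max$ are applied entrywise on $V_{n+1}$.

Define Chebyshev polynomials by $U_{-1}=0$, $U_0=1$ and $U_{k+1}(\zeta)=\zeta U_k(\zeta)-U_{k-1}(\zeta)$. Suppose $f(n)\in\mathbb R^{V_n}$ satisfies
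$$f(n+1)+f(n-1)=Af(n)+p(n),$$
with initial data $w=f(0)+f(1)$. Then for $n\ge1$,
$$f(n)=\ell_w(n)+\sum_{k=1}^{n-1}U_{n-1-k}(A)\,p(k),\qquad \ell_w(n)=U_{n-1}(A)w^{[1]}-U_{n-2}(A)w^{[0]}.\tag{2}$$

If $\mu_A\ge2$, put $g(n)=U_{n-1}(\mu_A)$. Then $g(n)=n$ if $\mu_A=2$, and $g(n)\asymp\rho^n$ if $\mu_A>2$. The operator $U_{n-1}(A)$ has norm $g(n)$, and $\ell_{\nu^{[1]}}(n)=g(n)\nu^{[n]}$.

Suppose $\mu_A=2$, and let $\Pi$ be the orthogonal projection onto $\ker(2-A)$. Changing signs on $V_1$ conjugates $A$ to $-A$. Eigenvalues other than $\pm2$ contribute $m$-periodic terms to $U_k(A)$. Diagonalizing therefore gives
$$U_k(A)f=2(k+1)(\Pi f)^{[n+k]}+O(|f|)\qquad(f\in\mathbb R^{V_n}),\tag{3}$$
$$\ell_w(n+m)-\ell_w(n)=2m\,\bigl(\Pi(w^{[1]}-w^{[0]})\bigr)^{[n]}.\tag{4}$$

### Positivity

We add one frozen variable, in the manner of [DK2, §2].

**Lemma 4.** Let $c(n)\in\mathbb Z_{\ge0}^{V_{n+1}}$, $n\ge0$, satisfy $c(n+1)+c(n-1)=Bc(n)$ for $n\ge1$. Then the solution of
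$$T(n+1)T(n-1)=\kappa^{c(n)}T(n)^A+T(n)^B\qquad(n\ge1)$$
with initial values $x_v$ consists of Laurent polynomials in $x,\kappa$ with nonnegative integer coefficients.

*Proof.* At step $n$ take the extended exchange matrix with the following entries, for $u\in V_n$ and $v\in V_{n+1}$, and zeros elsewhere:
$$b_{uv}=(A-B)_{vu},\quad b_{vu}=-(A-B)_{uv},\quad b_{\kappa v}=c_v(n),\quad b_{\kappa u}=-c_u(n-1).$$
Its principal part is skew-symmetrizable. The mutations at $V_{n+1}$ commute, and their exchange relations are the stated ones.

These mutations negate all entries with an index in $V_{n+1}$. For $u,u'\in V_n$ they replace $b_{u'u}$ by $(BA-AB)_{uu'}=0$. They replace $b_{\kappa u}$ by $-c_u(n-1)+(Bc(n))_u=c_u(n+1)$. The result is the matrix of step $n+1$.

So all $T_v(n)$ are cluster variables. The Laurent phenomenon [FZ] and the positivity theorem ([LS]; [GHKK, Theorem 4.10]) give the claim. ∎

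For $w\in\mathbb R^V$ and $z\in\mathbb R$, let $d_v(n;w,z)$ be the maximum of $w\cdot a+zk$ over the monomials $x^a\kappa^k$ of $T_v(n)$. It is subadditive and positively homogeneous in $(w,z)$. It is the solution, with initial data $w$, of
$$d(n+1)+d(n-1)=\max\bigl(zc(n)+Ad(n),\,Bd(n)\bigr).\tag{5}$$
In particular, $d(n;w):=d(n;w,0)$ is the $w$-degree of the solution of (1).

Let $t(n;w)=\log T(n)$ for the solution of (1) at $x=e^w$. By Lemma 4 with $c=0$, each entry of $t(n;w)$ is convex in $w$, and
$$d(n;w)\le t(n;w)\le t(n;w')+d(n;w-w').\tag{6}$$
Replacing $n$ by $1-n$ and exchanging $V_0,V_1$ preserves our hypotheses. So these facts about (1), and the bounds below, also hold in negative time.

## 3. Degree bounds

The idea is to split arbitrary initial data into two pieces, for each of which (5) can be solved explicitly.

**Proposition 5.** Let $\mu_A\ge2$. Then $\|T_v(n)\|$ is at least a positive constant times $g(n)$. It is $O(g(n))$ if $\mu_A>\mu_B$, and $O(n\,g(n))$ if $\mu_A=\mu_B$.

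*Proof.* By (5), $d(n;\nu^{[1]})=g(n)\nu^{[n]}$, which gives the lower bound. For the upper bounds it suffices to bound $d(n;w)$ from above for each fixed $w$, and then take for $w$ the coordinate vectors and their negatives.

*Case $\mu_A>\mu_B$.* Put $w'=w+R\nu^{[1]}$. For large $R$ and all $n\ge1$,
$$(A-B)\ell_{w'}(n)=(A-B)\ell_w(n)+R(\mu_A-\mu_B)\,g(n)\,\nu^{[n+1]}\ge0.\tag{7}$$
Hence $d(n;w')=\ell_{w'}(n)=O(g(n))$.

Next, $d(n;-\nu^{[1]})=a_n\nu^{[n]}$, where $a_0=0$, $a_1=-1$ and
$$a_{n+1}+a_{n-1}=\max(\mu_Aa_n,\mu_Ba_n).$$
If $a_n$ ever becomes positive, then from that point it increases and satisfies the linear recurrence with coefficient $\mu_A$. So $a_n\le O(g(n))$ in every case. Subadditivity gives
$$d(n;w)\le d(n;w')+R\,d(n;-\nu^{[1]})\le O(g(n)).$$

*Case $\mu_A=\mu_B$.* Let $\ell^B$ be defined like $\ell$, with $B$ in place of $A$. Suppose we have a splitting $w=w'+w''$, a number $z>0$, and a sequence $c(n)\in\ker(A-B)$ as in Lemma 4. Suppose also that, for $n\geq1$, both $(A-B)\ell_{w'}(n)$ and $(A-B)\ell^B_{w''}(n)$ lie between $-zc(n)$ and $zc(n)$. Then
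$$d(n;w',z)=\ell_{w'}(n)+z\sum_{k=1}^{n-1}U_{n-1-k}(A)c(k),\qquad d(n;w'',-z)=\ell^B_{w''}(n).\tag{8}$$
Indeed, the sum over $k$ lies in $\ker(A-B)$. So the first sequence always selects the first term in (5), and the second always selects the second term. By subadditivity, $d(n;w)$ is at most the sum of the two expressions in (8). It remains to choose the data.

Suppose $\mu_A=2$. Since $\ker(2-A)\cap\ker(2-B)=\mathbb R\nu$, we have
$$\ker(2-A)^\perp+\ker(2-B)^\perp+\mathbb R\nu^{[1]}=\mathbb R^V.$$
Decompose $w^{[1]}-w^{[0]}$ accordingly and change signs on $V_0$. By (4) and its analogue for $B$, we get $w=w_A+w_B+a\nu^{[1]}$ with $\ell_{w_A}$ and $\ell^B_{w_B}$ periodic. Take $w'=w_A+a\nu^{[1]}$ and $w''=w_B$. The line $\mathbb R\nu$ is rational, so we may take $c(n)=\tilde\nu^{[n+1]}$ for a positive integer vector $\tilde\nu\in\mathbb R\nu$. The hypotheses hold for large $z$, and (8) is $O(n^2)$.

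Suppose $\mu_A>2$. Take $w''=0$. The subspace $\ker(A-B)\cap\mathbb R^{V_0}$ is rational and contains $\nu^{[0]}$. Choose an integer vector $c(1)=R\nu^{[0]}+O(1)$ in it, and put $c(n)=U_{n-1}(A)c(1)$ for $n\ge0$. For large $R$, the entries of $c(n)$ on $V_{n+1}$ are at least $g(n)$. The hypotheses hold for large $z$, and (8) is $O(n\rho^n)$. ∎

This proves Theorem 1(3) and the degree estimate in Theorem 1(1).

## 4. Existence of linear recurrences

In §§4–5 we assume $\mu_B<\mu_A=2$. Sequences defined for one parity of $n$ are extended by zero.

As in (7), an integer vector $w=R\nu^{[1]}+O(1)$ with $R$ large satisfies
$$\bigl((A-B)\ell_w(n)\bigr)_v\ge n\qquad(n\ge1,\ v\in V_{n+1}).\tag{9}$$
Fix such a $w$. Let $F$ be the completion of $K$ for the discrete non-archimedean absolute value $|f|=e^{\deg_wf}$. Call $f$ *small* if $|f|<1$. The absolute value is trivial on $\mathbb Q$, so $\exp f$ and $\log(1+f)$ converge for small $f$.

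The next lemma is a function-field version of the rationality criterion of Borel and Dwork [Dw].

**Lemma 6.** Let $a_n$, $n\ge0$, be Laurent polynomials with $\|a_n\|=O(n)$, and let $\Sigma\subset F^\times$. Suppose that for every $R$ there is a monic polynomial $\Theta$, with simple roots all in $\Sigma$, such that $|\Theta(S^m)a_n|=O(e^{-Rn})$. Then there is a monic $\chi\in K[\zeta]$, with simple roots all in $\Sigma$, such that $\chi(S^m)a_n=0$ for large $n$.

*Proof.* Let $\Delta_N=\det(a_{i+j})_{0\le i,j<N}$. This is a Laurent polynomial with $\|\Delta_N\|=O(N^2)$. So either $\Delta_N=0$ or $\log|\Delta_N|\ge-R_0N^2$, where $R_0$ does not depend on $N$.

Choose $\Theta$ for some $R>2R_0$. Put $b=\Theta(S^m)a$ and $k=m\deg\Theta$. Unitriangular column operations replace each column $j\ge k$ by $(b_{i+j-k})_i$. The entries of the first $k$ columns have absolute value at most $e^{O(N)}$. Hence
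$$\log|\Delta_N|\le-RN^2/2+O(N).$$
Thus $\Delta_N=0$ for all large $N$. By Kronecker's Hankel criterion, the generating function of $a$ is rational over $K$.

So some nonzero polynomial in $S^m$ annihilates $a$ for large $n$. Let $\chi\in K[\zeta]$ be the monic one of least degree. Then $\chi(0)\ne0$, and $\chi$ remains minimal over $F$.

Running the recurrence $\chi(S^m)b=0$ backwards shows that any solution decaying faster than a certain exponential, depending only on $\chi$, is eventually zero. For large $R$ this applies to $b=\Theta(S^m)a$. Hence $\chi$ divides $\Theta$. ∎

We will also need truncated systems. For $J\subset\{1,\dots,r\}$ put $\Gamma_J=\bigcup_{j\in J}\Gamma_j$. Define $T^J$ by (1), with the second monomial deleted whenever $v\notin\Gamma_J$. Put
$$\theta_J=(2-B)^{-1}\sum_{j\notin J}\delta^j .$$
Then $A\theta_J=2\theta_J\ge B\theta_J$, with equality in the last inequality exactly on $\Gamma_J$. So $d(n;\theta_J)=\theta_J^{[n]}$. By induction, $T^J_v(n)$ is the part of $T_v(n)$ of top $\theta_J$-degree. In particular it is a Laurent polynomial with $\|T^J_v(n)\|=O(n)$.

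The system $X=T^{\emptyset}$ is monomial: $X(n+1)X(n-1)=X(n)^A$. By (4),
$$X_v(n+m)=\xi_j^{\delta_v}X_v(n)\qquad(v\in\Gamma_j),\tag{10}$$
where $\xi_j$ is a nonconstant Laurent monomial in the variables of $\Gamma_j$. Its exponents are integers because some $\delta_v=1$. By specialization, every solution of the monomial recurrence in $F^\times$ satisfies (10), with suitable elements of $F^\times$ in place of the $\xi_j$.

**Proposition 7.** For each $J$ there are $\lambda_j=\lambda_j^J\in F^\times$ such that, for $v\in\Gamma_j$:

- (a) $T_v^J(n+m)/T_v^J(n)\to\lambda_j^{\delta_v}$ as $n\to\infty$ with $v\in V_n$.
- (b) $\lambda_j/\xi_j-1$ is small, and it is zero if and only if $j\notin J$.
- (c) For some monic $\chi\in K[\zeta]$ we have $\chi(S^m)T_v^J(n)=0$ for large $n$. The roots of $\chi$ are simple and have the form $\lambda^{\delta_v\omega_j-\gamma}$ with $\gamma\in\sum_{i\in J}\mathbb Z_{\ge0}\alpha_i$. One of them is $\lambda_j^{\delta_v}$.

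*Proof.* Write $T$ for $T^J$. For $v\in V_{n+1}$ put $Y_v(n)=(T(n)^{B-A})_v$ if $v\in\Gamma_J$, and $Y_v(n)=0$ otherwise. Then
$$T(n+1)T(n-1)=T(n)^A\,(1+Y(n)).$$
By (9) and induction, $T_v(n)/X_v(n)-1$ is small for $n\ge0$, and $|Y_v(n)|\le e^{-n}$ for $n\ge1$. Put
$$p(n)=\log(1+Y(n)),\qquad q(n)=\sum_{k>n}U_{k-n-1}(A)\,p(k).$$
The sum converges because the matrices have integer entries. The vector $q(n)$ is supported on $V_n$, and $|q_v(n)|\le e^{-n-1}$. The Chebyshev recurrence gives
$$q(n+1)+q(n-1)=Aq(n)+p(n).$$
Hence $Z(n)=T(n)e^{-q(n)}$ solves the monomial recurrence exactly. Define $\lambda_j$ by $Z_v(n+m)=\lambda_j^{\delta_v}Z_v(n)$. Part (a) follows, and so does the smallness in (b).

For the rest of (b), let $f(n)=\log(T(n)/X(n))$. It satisfies $f(n+1)+f(n-1)=Af(n)+p(n)$ with zero initial data. Therefore
$$\langle\delta^j,f(n+1)-f(n)\rangle=\sum_{k=1}^n\langle\delta^j,p(k)\rangle .$$
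By (a), $f_v(n+m)-f_v(n)\to\delta_v\log(\lambda_j/\xi_j)$. So $\log(\lambda_j/\xi_j)$ is a positive rational multiple of $\sum_{k\ge1}\langle\delta^j,p(k)\rangle$. This sum is zero if $j\notin J$. If $j\in J$, each $p_v(k)$ in it has as leading form a monomial with coefficient 1. Such leading forms cannot cancel, so the sum is nonzero.

For (c), put $\hat Y(n)=Y(n)\,e^{(A-B)q(n)}$. On $\Gamma_J$ this equals $Z(n)^{B-A}$. By the definition of $\alpha_i$,
$$\hat Y_v(n+m)=\lambda^{-\delta_v\alpha_i}\,\hat Y_v(n)\qquad(v\in\Gamma_i,\ i\in J).$$
Since $|\hat Y_v(n)|\le e^{-n}$, we have $|\lambda^{-\alpha_i}|<1$ for $i\in J$.

Let $\mathcal E$ be the $F$-span of all sequences with $a_{n+m}=\lambda^{-\gamma}a_n$ for some nonzero $\gamma\in\sum_{i\in J}\mathbb Z_{\ge0}\alpha_i$. It is closed under products and contains the entries of $\hat Y$. The operation $p\mapsto q$ commutes with $S^m$, so it preserves vectors with entries in $\mathcal E$. It also preserves the bound $O(e^{-Rn})$ for $R>0$.

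We claim that the entries of $q$ lie in $\mathcal E+O(e^{-Rn})$ for every integer $R\ge1$. For $R=1$ this is known. Assume it for $R$. Truncating the exponential series gives
$$e^{(B-A)q}\in1+\mathcal E+O(e^{-Rn}).$$
Multiplying by $\hat Y$ gains a factor $e^{-n}$, so $Y\in\mathcal E+O(e^{-(R+1)n})$. Truncating the logarithm gives the same for $p$, and hence for $q$. This proves the claim.

Thus $T_v\in Z_v\cdot\bigl(1+\mathcal E+O(e^{-Rn})\bigr)$ for every $R$, while $|Z_v(n)|\le e^{O(n)}$. Lemma 6 now gives $\chi$. Finally, divide $\chi(S^m)T_v(n)=0$ by $T_v(n)$ and let $n\to\infty$. By (a), $\chi(\lambda_j^{\delta_v})=0$. ∎

The $\xi_j$ involve disjoint sets of variables. So by (b), for each $J$ the elements $(\lambda^J)^\omega$, $\omega\in P$, have distinct leading monomials. They are therefore linearly independent over $\mathbb Q$.

## 5. The Weyl group

### Proof of Theorem 2

Let $\lambda=\lambda^J$ with $J=\{1,\dots,r\}$.

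**Step 1: conservation and integrality.** Let $\chi_v\in K[\zeta]$ be the monic polynomial of least degree with $\chi_v(S^m)T_v(n)=0$ for large $n$. The polynomial $\varphi(\chi_v)$ has the same property, so $\varphi(\chi_v)=\chi_v$. Applying powers of $\varphi^{-1}$ shows that the recurrence holds for all $n\in\mathbb Z$.

By Proposition 7, and the last argument in its proof, for $v\in\Gamma_j$ we have
$$\chi_v=\prod_{\omega\in\Lambda_v}(\zeta-\lambda^\omega),\qquad \delta_v\omega_j\in\Lambda_v\subset\delta_v\omega_j-Q_+ .$$

Let $\mathcal L$ be the ring of integer Laurent polynomials in any one cluster. It contains every $T_v(n)$. Consider the $\mathcal L$-module spanned by the sequences $S^{mk}T_v$, $k\in\mathbb Z$. Its elements are determined by $m\deg\chi_v$ consecutive values. Since $\mathcal L$ is Noetherian, the module is finitely generated.

By Cayley–Hamilton applied to $S^{\pm m}$, the roots of $\chi_v$ and their inverses are integral over $\mathcal L$. Taking $\delta_v=1$ shows that every $\lambda_j^{\pm1}$ is integral. As $\mathcal L$ is integrally closed,
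$$\mathbb Z[\lambda_1^{\pm1},\dots,\lambda_r^{\pm1}]\cap K\subset\mathcal L .\tag{11}$$

**Step 2: degeneration to one component.** Fix $i$ and put $\theta=\theta_{\{i\}}$. Let $\mathcal R\subset F$ be the closed subring of convergent series $\sum c_ax^a$, with $c_a\in\mathbb Q$, in which every exponent satisfies $\theta\cdot a\le0$. Keeping only the terms with $\theta\cdot a=0$ defines a continuous ring homomorphism $f\mapsto\bar f$ of $\mathcal R$. It sends Laurent polynomials to Laurent polynomials.

Take $v\in\Gamma_j$ with $\delta_v=1$, and put $f_n=T_v(n)/X_v(n)$ for $n\ge0$ of the right parity. Then $f_n\in\mathcal R$ and $\bar f_n=T_v^{\{i\}}(n)/X_v(n)$. Since $f_n-1$ is small, $f_n$ is a unit of $\mathcal R$. The monomial $\xi_j$ has $\theta$-degree zero. Therefore
$$\lambda_j=\xi_j\lim_{n\to\infty}f_{n+m}/f_n$$
is a unit of $\mathcal R$, and $\bar\lambda_j=\lambda_j^{\{i\}}$.

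By (11), the two polynomials $\prod_{\omega\in\Lambda_v}(\zeta-\lambda^{\pm\omega})$ have coefficients in $\mathbb Z[x^{\pm1}]$, for every $v$. Hence so do
$$\prod_{\omega\in\Lambda_v}(\zeta-\bar\lambda^{\omega})\quad\text{and}\quad\prod_{\omega\in\Lambda_v}(\zeta-\bar\lambda^{-\omega}).\tag{12}$$

**Step 3: the reflection $s_i$.** By Proposition 7(b), $\bar\lambda_j=\xi_j\in K$ for $j\ne i$.

We claim that $\bar\lambda_i\notin K$. Otherwise, by (12), it would be a unit of $\mathbb Z[x^{\pm1}]$, hence a monomial up to sign. It would then equal its leading monomial $\xi_i$, contrary to Proposition 7(b).

By Proposition 7(c) for $J=\{i\}$, the element $\bar\lambda_i$ therefore has a conjugate over $K$ of the form $\bar\lambda^{\omega_i-k\alpha_i}$ with $k\ge1$. Let $s$ be the endomorphism of $P$ with
$$s\omega_i=\omega_i-k\alpha_i,\qquad s\omega_j=\omega_j\quad(j\ne i).$$
The corresponding $K$-embedding $K(\bar\lambda_i)\to F$ sends $\bar\lambda^\omega$ to $\bar\lambda^{s\omega}$. It permutes the roots of the polynomials (12), so $s$ permutes each $\Lambda_v$.

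The union of the $\Lambda_v$ is finite and contains a basis of $P$, so $s$ has finite order. Its determinant is $1-kC_{ii}<1$, and must therefore be $-1$. Thus $k=2/C_{ii}$ and $s=s_i$.

**Step 4: conclusion.** Each $\Lambda_v$ is $W$-invariant, so $\Lambda_v\subset\Omega_v$. This proves the recurrence in part 2. Moreover,
$$W\delta_v\omega_j\subset\Lambda_v\subset\Omega_v\subset\operatorname{conv}(W\delta_v\omega_j),$$
where the last inclusion is the standard description of a weight polytope. So the vertex set of $\operatorname{conv}\Lambda_v$ is $W\delta_v\omega_j$.

The field $K(\lambda)$ is the splitting field of the $\varphi$-invariant polynomial $\prod_v\chi_v$, so $\varphi$ extends to it. Consider any automorphism of $K(\lambda)$ whose restriction to $K$ is the identity or $\varphi$. It permutes the roots of each $\chi_v$. These roots generate the group $\{\lambda^\omega\}\cong P$, so it induces a linear automorphism of $P$ preserving each $\Lambda_v$. This automorphism preserves the vertex sets, hence each $W\omega_j$.

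Thus $I_j$ is fixed by all these automorphisms, which means that $I_j\in K$ and $\varphi I_j=I_j$. By (11), $I_j$ is an integer Laurent polynomial in every cluster.

Finally, $\omega\mapsto\lambda^\omega$ embeds $\mathbb Z[P]$ in $F$. The ring $\mathbb Z[P]^W$ is the polynomial ring on the orbit sums of the fundamental weights [Bo, VI.3.4]. This gives the algebraic independence of the $I_j$ and the statement about coefficients. ∎

### End of the proof of Theorem 1(1)

Fix positive real initial values. Put
$$t(n)=\log T(n),\qquad y(n)=(A-B)t(n),\qquad p(n)=\log(1+e^{-y(n)}).$$
Then $t(n+1)+t(n-1)=At(n)+p(n)$.

The sequence $\sigma(n)=\langle\nu,t(n)\rangle$ has second difference $\langle\nu,p(n)\rangle>0$. The recurrence of Theorem 2 is monic with Laurent coefficients, so it specializes to our initial values and gives $\sigma(n)\le O(n)$. Hence $\sum_{n\ge1}|p(n)|<\infty$. By (2) and (3),
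$$t(n)=n\beta^{[n]}+o(n),\qquad\beta=2\Pi\Bigl(t(1)-t(0)+\sum_{k\ge1}p(k)\Bigr).$$
It remains to show that $\beta>0$.

From $t(n+1)+t(n-1)\ge Bt(n)$ we get $(2-B)\beta\ge0$. The matrix $(2-B)^{-1}=\sum_k B^k/2^{k+1}$ is nonnegative, so $\beta\ge0$.

Since $p(n)\to0$, we have $(2-\mu_B)\sigma(n)=\langle\nu,y(n)\rangle\to+\infty$. A convex sequence tending to $+\infty$ has positive limiting slope, so $\beta\ne0$.

Finally $(A+B)\beta\le4\beta$, and irreducibility forces $\beta>0$. ∎

## 6. The affine ⊠ affine case

Now let $\mu_A=\mu_B=2$, and put $M=(A+B)/2$. We prove Theorem 3, which implies Theorem 1(2).

**Step 1: one exact solution.** Define
$$\Psi(\tau)=\tfrac12\log(e^{A\tau}+e^{B\tau})$$
entrywise on $\mathbb R^V$. We find $\tau\in\mathbb R^V$ and $\gamma\in\mathbb R$ with $\Psi(\tau)=\tau+\gamma\nu$. This is a case of the nonlinear Perron–Frobenius theorem [GG], and we include the short proof.

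The map $\Psi$ preserves order and commutes with translation by multiples of $\nu$. So it is nonexpansive for the norm $\max_v|\tau_v|/\nu_v$. For $0<\varepsilon<1$, the contraction $\tau\mapsto\Psi((1-\varepsilon)\tau)$ has a fixed point $\tau_\varepsilon$, and the norm of $\varepsilon\tau_\varepsilon$ is at most that of $\Psi(0)$. Put $\tau'_\varepsilon=(1-\varepsilon)\tau_\varepsilon$. Then
$$(M/2-1)\tau'_\varepsilon\le\Psi(\tau'_\varepsilon)-\tau'_\varepsilon=\varepsilon\tau_\varepsilon .$$
The left side is bounded above and orthogonal to $\nu>0$, so it is bounded. Hence $\tau'_\varepsilon$ is bounded modulo $\ker(M-2)=\mathbb R\nu$. Along some sequence $\varepsilon\to0$ it converges modulo $\mathbb R\nu$ to a vector $\tau$, and $\varepsilon\tau_\varepsilon$ converges to a multiple $\gamma\nu$. These have the required property.

It follows that $t(n)=(\tau+\gamma n^2\nu)^{[n]}$ is the logarithm of a solution of (1). By (6) and Proposition 5, there is a constant $R_0$ with
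$$d_v(n;w)\le t_v(n;w)\le R_0\,n^2(1+|w|)\qquad(n\ne0).\tag{13}$$

**Step 2: a convex conserved quantity.** We treat the real and tropical systems together. Let $f(n)$ be $t(n;w)$ or $d(n;w)$. Correspondingly, let $\psi(a)$ be $\log(e^{a/2}+e^{-a/2})$ or $|a|/2$. With $y(n)=(A-B)f(n)$ we have
$$f(n+1)+f(n-1)=Mf(n)+\psi(y(n)),\tag{14}$$
$$y(n+1)+y(n-1)=My(n)+(A-B)\psi(y(n)).$$

Thus $y=y(0)+y(1)=(A-B)w$ evolves autonomously in $\mathcal Y=\operatorname{im}(A-B)$. This space is the direct sum of its parts supported on $V_0$ and on $V_1$. The time-two map $\Phi$ is a composition of two maps of the form
$$(a,b)\mapsto(G(b)-a,\ b),\tag{15}$$
one for each order of the summands, with $G$ continuous. In particular $\Phi$ is a homeomorphism preserving Lebesgue measure.

The sequence $\sigma(n)=\langle\nu,f(n)\rangle$ has second difference
$$h(n)=\langle\nu,\psi(y(n))\rangle,$$
which is at least a positive constant times $|y(n)|$. Define
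$$e_n(y)=\frac{\sigma(n)+\sigma(-n)-2\sigma(0)}{n^2}=\frac1{n^2}\sum_{|k|<n}(n-|k|)\,h(k),\qquad E=\limsup_{n\to\infty}e_n .$$
The first expression is convex in $w$, because $\sigma(0)$ is linear in $w$. The second is nonnegative and depends only on $y$. By (13), $E$ is a finite convex function on $\mathcal Y$, and hence continuous. Also
$$\frac1n\sum_{|k|\le n}h(k)\le4\,e_{2n}(y).\tag{16}$$
Shifting time by one changes each weight $n-|k|$ by at most 1. By (16) it changes $e_n$ by $O(1/n)$. So $E$ does not depend on the choice of time origin, and in particular $E\circ\Phi=E$.

**Step 3: $E$ is proper.** Consider first the tropical system. There $E$ is positively homogeneous, so $\mathcal Z=\{E=0\}$ is a closed convex cone with $\Phi\mathcal Z=\mathcal Z$. We show that $\mathcal Z=\{0\}$.

Give each convex cone a Lebesgue measure on its linear span. We claim that $\Phi$ multiplies the measure on $\mathcal Z$ by a constant.

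Let $\mathcal Z'$ be the image of $\mathcal Z$ under the first map (15). It is also a convex cone, by Step 2 with the time origin shifted by one. The two cones have the same projection to the $b$-coordinate, and corresponding fibres are point reflections of each other.

Over the relative interior of this projection, the affine hull of each fibre of $\mathcal Z$ is a translate of $\operatorname{span}\mathcal Z\cap\{b=0\}$. The same holds for $\mathcal Z'$, so these two subspaces coincide. By Fubini's theorem, (15) multiplies measure by a constant. The second map is treated in the same way, which proves the claim.

Replacing $\Phi$ by $\Phi^{-1}$ if necessary, assume the constant is at least 1. Suppose $\mathcal Z\ne\{0\}$, and normalize $\mathcal B=\{y\in\mathcal Z:|y|\le1\}$ to have measure 1. The set $\frac12\mathcal B$ has measure at most $\frac12$, and so does its preimage under $\Phi^k$ for every $k\ge0$. Therefore
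$$\int_{\mathcal B}\min(1,|\Phi^ky|)\,dy\ge\tfrac14\qquad(k\ge0).$$
But by (16), the Cesàro averages of the integrand tend to zero at every point of $\mathcal Z$. This contradicts dominated convergence. So $\mathcal Z=\{0\}$.

By homogeneity and continuity, the tropical $E(y)$ is at least a positive constant times $|y|$. By (6), the real $E$ is at least the tropical one. So both have compact sublevel sets, and every real or tropical orbit $y(n)$ is bounded. This proves Theorem 3(2).

**Step 4: the limit.** By the Perron–Frobenius theorem, $M$ has spectrum in $(-2,2)$ on the orthogonal complement of $\nu^{[0]}$ and $\nu^{[1]}$. The operators $U_k(M)$ are bounded there. The forcing term in (14) is bounded by Step 3. Formula (2), with $M$ in place of $A$, now gives
$$f(n)=\sigma(n)\,\nu^{[n]}+O(n).\tag{17}$$

Consider the convex functions
$$e_n^+(y)=\frac{\sigma(n)-\sigma(0)-n(\sigma(1)-\sigma(0))}{n^2}=\frac1{n^2}\sum_{k=1}^{n-1}(n-k)\,h(k).$$
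They lie between $0$ and $e_n$, so they are locally uniformly bounded.

Apply Birkhoff's ergodic theorem on the compact invariant sets $\{E\le R\}$. For almost every $y$, the forward and backward averages of $h(k)$ exist and are equal. At such a point, $E(y)$ is this average and $e_n^+(y)\to E(y)/2$.

Locally uniformly bounded convex functions are locally equi-Lipschitz. Since $E$ is continuous, it follows that $e_n^+\to E/2$ at every point. By (17),
$$n^{-2}f_v(n)\to\nu_v\,E(y)/2 .\tag{18}$$
In the real case $h$ is bounded below by a positive constant, so $E>0$. Taking $H=E/2$ proves Theorem 3(1).

**Step 5: degrees.** Let $w$ be an integer vector, and consider the tropical system. Then $y(n)$ is bounded and has integer entries. Since $\Phi$ is bijective, $y(n)$ is periodic. So
$$d(n+1)+d(n-1)-Ad(n)=\max(0,-y(n))$$
is periodic, with a period $m'$ that we may take divisible by $m$.

Then $(S^{m'}-1)d$ solves the homogeneous equation, and (4) gives $(S^{m'}-1)^3d=0$. Thus $d_v(n)$ is a quasi-polynomial of degree at most 2. By (18) and Step 3, its quadratic coefficient is positive whenever $(A-B)w\ne0$.

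This applies when $w$ is a coordinate vector or its negative. Indeed, $A$ and $B$ have disjoint supports and $A+B$ is irreducible, so no column of $A-B$ vanishes. This proves Theorem 3(3), and completes the proof of Theorem 1. ∎
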